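\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\def\Ai{{\rm Ai}}
\def\tr{{\rm tr}\,}
\def\diag{{\rm diag}}

\begin{document}
\title{\bf KPZ equation, Dyson's Brownian motion\\ and\\
an exact equivalence at finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The law of the KPZ equation at one point is known to be expressed
through the Airy point process. We extend this relation to the whole
spatial profile, at every finite time. The narrow wedge solution of the
stochastic heat equation is equal in law, as a process in space, to
$\sum_k|u_k(x)|^2e^{\ell_k(x)}$. Here $\ell$ is a rescaled Airy line
ensemble and $u$ is a Gaussian vector carried by an explicit random
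rotation. With an external source, the Airy line ensemble is replaced
by the GUE--GOE$^2$ process of Imamura and Sasamoto.

As a consequence, for large $t$ the centred but unscaled KPZ height
differs from a multiple of the Airy process by a single independent
Gumbel variable, up to an error exponentially small in $t^{1/3}$.
The proof uses a Brownian motion $G$ on triangular matrices. The
eigenvalues of $\log GG^*$ perform exactly Dyson's Brownian motion,
while a quadratic form in $GG^*$ converges to the stochastic heat
equation.

\vspace{3mm}\noindent
[Keywords: KPZ equation, Airy line ensemble, random matrices,
eigenvector flow]
\end{abstract}

\section{Introduction}
Growing surfaces in the Kardar--Parisi--Zhang (KPZ) class \cite{KPZ}
fluctuate like the largest eigenvalue of a random matrix. For the
polynuclear growth (PNG) droplet, the height profile converges to the
Airy process, the top line at the edge of Dyson's Brownian motion
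\cite{PS}. Imamura and Sasamoto \cite{IS} showed that an external source
in the PNG model corresponds to a deterministic source in the matrix.
This describes the transition from the GUE Tracy--Widom law to GOE$^2$,
jointly at any number of points. These are statements about the limit of
infinite time.

For the KPZ equation the relation is closer. Its one-point law was
computed in \cite{ACQ,SS,CLR,Do}. Borodin and Gorin \cite{BG} observed
that, for every finite time, the answer is a multiplicative statistic of
the Airy point process $\{a_k\}$. Equivalently, the narrow wedge solution
$\log Z$ satisfies
\begin{equation}\label{onept}
 Z(t,0)\overset{d}{=}e^{-t/24}\sum_{k\ge1}E_k\,e^{(t/2)^{1/3}a_k},
\end{equation}
with independent standard exponential variables $E_k$. Gorin and Sodin
\cite{GS} obtained the right side as the limit of a matrix element of a
high power of a random matrix. Imamura, Mucciconi and Sasamoto
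\cite{IMS} explained discrete identities of this type by a bijection.

All these identities concern one point. At several points, the replica
formulas of \cite{PrS,ISS} rest on a factorization assumption. The KPZ
line ensemble \cite{CH2} has a soft repulsion and no known determinantal
structure. Convergence of the KPZ equation to the Airy process was
proved by other means \cite{QS,Vi,Wu}. To our knowledge, no exact relation
between the finite-time profile and Dyson's Brownian motion has been known.

Here we prove such a relation (Theorem \ref{main}). As $x$ varies, the
points $a_k$ in \eqref{onept} move as the Airy line ensemble, and the
weights $E_k$ move as squared components of eigenvectors. The same holds
with an external source, where the lines are those of \cite{IS}. The
proof does not use \eqref{onept}, the Bethe ansatz or symmetric functions,
so it is also a new derivation of the one-point formula. From the
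identity we deduce the convergence to the Airy process with the optimal
rate $t^{-1/3}$, together with the first correction to the multi-point
laws (Theorem \ref{long}).

The matrix process we use is classical. Its eigenvalue and eigenvector
equations go back to \cite{NRW}, and its relation to Dyson's Brownian
motion is found in \cite{ABJ,BJ,JO}. Its edge was studied, for a different
drift, in \cite{Ahn}. The eigenvector equation is a hyperbolic analogue
of the one in \cite{BY}. Products of positive polymer transfer matrices
were recently examined numerically from a spectral point of view in
\cite{MSMK}. The new observation is that the partial norms of a vector
multiplied by our triangular matrix obey a closed equation, which is a
discrete stochastic heat equation. We take its limit by the martingale
method of Bertini and Giacomin \cite{BeG}.

Section \ref{results} defines the two models and states the results.
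Section \ref{proofs} introduces the triangular matrix, describes one
observable of it in two ways, and takes the limit of each description.
Section \ref{concl} contains concluding remarks.

\section{KPZ equation and Dyson's Brownian motion with a source}
\label{results}
\subsection{KPZ equation with external source}
The solution of the KPZ equation is $\log Z$, where
\begin{equation}\label{she}
 \partial_tZ=\tfrac12\partial_x^2Z+Z\xi
\end{equation}
and $\xi$ is space-time white noise. For $w\in\R$ we take the initial
measure
\begin{equation}\label{init}
 Z_0=\delta_0+\mathcal E\,e^{B(x)-wx}\,1_{x>0}\,dx .
\end{equation}
Here $\mathcal E$ is a standard exponential variable, $B$ is a standard
Brownian motion, and $\mathcal E,B,\xi$ are independent. This is a droplet
with a source on one side. The value $w=\infty$ stands for the narrow
wedge $Z_0=\delta_0$.

Let $\Phi_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. By $Z$ we mean the adapted
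solution of
\begin{equation}\label{mild}
 Z(t,x)=\Phi_t*Z_0(x)+\int_0^t\!\!\int\Phi_{t-t'}(x-x')Z(t',x')\,\xi(dt'dx')
\end{equation}
that satisfies, on bounded time intervals and for some $C,K$,
\begin{equation}\label{class}
 \E Z(t,x)^2\le C\big(t^{-1/2}\Phi_t(x)+e^{K|x|}\big).
\end{equation}
Picard iteration shows that it exists, is unique, and is given by its
chaos expansion.

\subsection{Random matrix with deterministic source}
Let $H(r)$ be an $N\times N$ Hermitian Brownian motion with $H(0)=0$ and
$\E|H_{ij}(r)|^2=r$. Let $\lambda_1(r)>\dots>\lambda_N(r)$ be the
eigenvalues of
\begin{equation}\label{dbm}
 H(r)+r\,\diag(a,0,\dots,0).
\end{equation}
Take $a=\sqrt N(1-\omega N^{-1/3})$ if $\omega\in\R$, and $a=0$ if
$\omega=\infty$. Up to the time inversion $H(r)\mapsto rH(1/r)$ and a
rescaling, this is the multi-matrix model of \cite{IS}. Their parameter
$\tau$ is our $-y$. We use three known facts.

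\begin{itemize}
\item[(a)] The curves
$N^{1/6}\big(\lambda_k(1+2yN^{-1/3})-2\sqrt N-2yN^{1/6}\big)$, $k\ge1$,
converge jointly in law, locally uniformly in $y$, to continuous curves
$A^\omega_1(y)>A^\omega_2(y)>\cdots$. See \cite{PS,IS,ADvM} for the
finite-dimensional laws and \cite{CH1} for the uniform convergence; see
also \cite{Di}. The ensemble $A^\infty$ is the parabolic Airy line ensemble.

\item[(b)] For fixed $y$ the points $A^\omega_k(y)+y^2$ form a
determinantal process with kernel $K_{\omega-y}$ \cite{IS,Pe}, where
\[
 K_\omega(s,s')=\int_0^\infty\Ai(s+v)\Ai(s'+v)\,dv+\Ai(s)\,b_\omega(s').
\]
Here $b_\infty=0$, and
\[
 b_\omega(s)=\begin{cases}
 \int_0^\infty e^{-\omega v}\Ai(s-v)\,dv,&\omega\ge0,\\
 e^{\omega^3/3-\omega s}-\int_0^\infty e^{\omega v}\Ai(s+v)\,dv,&\omega<0.
 \end{cases}
\]
In particular $A_1^0(0)$ has the GOE$^2$ law.

\item[(c)] Almost surely $k^{-2/3}A^\omega_k(y)\to-(3\pi/2)^{2/3}$ as
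$k\to\infty$, locally uniformly in $y$. For $\omega=\infty$ this follows
from the point locations and the modulus of continuity in \cite{DV}.
For finite $\omega$, rank one interlacing in \eqref{dbm} gives a coupling with
\begin{equation}\label{inter}
 A^\omega_1\ge A^\infty_1\ge A^\omega_2\ge A^\infty_2\ge\cdots,
\end{equation}
and the claim follows.
\end{itemize}

\subsection{The equivalence}
Fix $t>0$, $w\in(-\infty,\infty]$ and an interval $[-L,L]$. Put
\begin{equation}\label{ell}
 \sigma=(t/2)^{1/3},\qquad \omega=\sigma w,\qquad
 \ell_k(x)=\sigma A^\omega_k\Big(\frac{x}{2\sigma^2}\Big)-\frac t{24},
\end{equation}
and
\begin{equation}\label{gam}
 \gamma_{kl}(x)=\frac1{2\sinh\frac12\big(\ell_k(x)-\ell_l(x)\big)}
 \quad(k\ne l),\qquad\gamma_{kk}=0 .
\end{equation}
Let $g=(g_1,g_2,\dots)$ be a row of independent standard complex Gaussian
variables, $\E|g_k|^2=1$. Let $W_{kl}=\overline{W_{lk}}$, $k<l$, be
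independent complex Brownian motions with $|dW_{kl}|^2=dx$. We take
$g,W,\ell$ independent. Given $\ell$, consider the It\^o system
\begin{equation}\label{flow}
 du_k=\sum_l\gamma_{kl}\,u_l\,dW_{lk}-\frac12\sum_l\gamma_{kl}^2\,u_k\,dx,
 \qquad u(-L)=g .
\end{equation}
A solution is required to be adapted, continuous, and to satisfy
$\E[|u_k(x)|^2\mid\ell]=1$ for all $k$ and $x$. The matrix
$(\gamma_{kl}\,dW_{lk})$ is anti-Hermitian, so \eqref{flow} is a random
rotation.

\begin{theorem}\label{main}
For almost every $\ell$, the system \eqref{flow} has a unique solution.
For each $x$, the row $u(x)$ has the law of $g$ and is independent of
$\ell$. The solution of \eqref{she}, \eqref{init} satisfies
\begin{equation}\label{identity}
 \big(Z(t,x)\big)_{|x|\le L}\ \overset{d}{=}\
 \Big(\sum_{k\ge1}|u_k(x)|^2\,e^{\ell_k(x)}\Big)_{|x|\le L},
\end{equation}
and the series converges uniformly almost surely.

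Moreover $u(x)=gU(x)$, where $U(x)$ is a matrix with orthonormal columns
which depends only on $\ell$ and $W$. For every finite measure $\mu$ on
$[-L,L]$,
\begin{equation}\label{laplace}
 \E\exp\Big(-\int Z(t,x)\,\mu(dx)\Big)
 =\E\det\Big(1+\int U(x)\,\diag(e^{\ell_k(x)})\,U(x)^*\,\mu(dx)\Big)^{-1}.
\end{equation}
\end{theorem}

With $\mu=\sum_js_j\delta_{x_j}$, formula \eqref{laplace} gives the
multi-point Laplace transform. For $w=\infty$, time reversal shows that
its left side is also $\E e^{-Z^\mu(t,0)}$, where $Z^\mu$ is the solution
started from $\mu$. At one point the rotation drops out:
\[
 \E e^{-sZ(t,0)}=\E\prod_{k\ge1}\frac1{1+s\,e^{\sigma A^\omega_k(0)-t/24}} .
\]
For $w=\infty$ this is the identity of \cite{BG}. For $w=0$ it expresses
the finite-time law through the GOE$^2$ kernel $K_0$.

When $t$ is large the lines $\ell_k$ are far apart, and $u_1$ hardly moves.
This gives our second result.

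\begin{theorem}\label{long}
Fix $\omega\in(-\infty,\infty]$ and $M>0$, and take $w=\omega/\sigma$.
For each $t\ge2$ one can couple $Z(t,\cdot)$ with $A^\omega$ and a standard
exponential variable $E$, independent of $A^\omega$, so that
\begin{equation}\label{coupling}
 \log Z(t,2\sigma^2y)+\frac t{24}=\sigma A_1^\omega(y)+\log E+R_t(y),
 \qquad|y|\le M,
\end{equation}
and the following holds. With
$\delta=\min_{|y|\le M}(A^\omega_1-A^\omega_2)>0$, the variables
\[
 \sigma^{-1}e^{\sigma\delta/2}\sup_{|y|\le M}|R_t(y)|
\]
are bounded in probability as $t\to\infty$.

Let $X_t(y)$ be the left side of \eqref{coupling} divided by $\sigma$.
For $F\in C^1(\R^m)$ with bounded gradient, and with
$\mathbf A=(A_1^\omega(y_1),\dots,A_1^\omega(y_m))$,
\begin{equation}\label{expansion}
 \E F\big(X_t(y_1),\dots,X_t(y_m)\big)
 =\E F(\mathbf A)-\frac{\gamma_{\rm E}}\sigma\sum_{j=1}^m\E\,\partial_jF(\mathbf A)
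 +o(\sigma^{-1}),
\end{equation}
where $\gamma_{\rm E}$ is Euler's constant.
\end{theorem}

The height in \eqref{coupling} is not divided by $t^{1/3}$, and the
variable $E$ is the same at all points.

\section{Triangular matrix picture}\label{proofs}
\subsection{Brownian motion on triangular matrices}
Let $H^+$ be the upper triangular part of $H$ with its diagonal halved,
so that $H=H^++(H^+)^*$. For a real diagonal matrix
$\mathsf a=\diag(a_1,\dots,a_N)$ define
\begin{equation}\label{G}
 dG=G\big(dH^++(\tfrac18+\tfrac12\mathsf a)\,dr\big),\qquad G(0)=1,
 \qquad P=GG^* .
\end{equation}
The matrix $G$ is upper triangular and $G_{jj}^2=e^{H_{jj}+a_jr}$.
Since $dH^+(dH^+)^*=\diag(N-j+\frac14)\,dr$, It\^o's formula gives
\begin{equation}\label{P}
 dP=G\big(dH+\diag(a_j+N-j+\tfrac12)\,dr\big)G^* .
\end{equation}
Our observable is $gPg^*$, where $g$ is an independent standard complex
Gaussian row of length $N$. Its first description is spectral.

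\begin{proposition}\label{spectral}
Let $r_0>0$ and let $\lambda(r)$ be the eigenvalues of $H(r)+r\mathsf a$.
Let $u$ solve the $N$-dimensional system \eqref{gam}, \eqref{flow} with
$\lambda$ in place of $\ell$, started at time $r_0$, with $g$ and $W$
independent of $\lambda$. Then
\[
 \big(gP(r)g^*\big)_{r\ge r_0}\overset d=
 \Big(\sum_{k=1}^N|u_k(r)|^2e^{\lambda_k(r)}\Big)_{r\ge r_0}.
\]
\end{proposition}

\begin{proof}
Let $\mathbb D_{\mathsf a}$ be the law of the eigenvalue process of
$H(r)+r\mathsf a$. Let
$J_{\mathsf a}(\lambda)=\int e^{\tr(\mathsf aV\lambda V^*)}dV$, where $dV$
is the Haar measure on the unitary group. Girsanov's theorem and the
unitary invariance of $H$ show that, up to time $r$,
\begin{equation}\label{rn}
 d\mathbb D_{\mathsf a}/d\mathbb D_0
 =J_{\mathsf a}(\lambda(r))\,e^{-r\,\tr\mathsf a^2/2}.
\end{equation}

We first take $\mathsf a=\rho$, where $\rho_j=j-\frac{N+1}2$. Since
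$P^{-1/2}G$ is unitary, \eqref{P} becomes
\[
 dP=P^{1/2}\,d\tilde H\,P^{1/2}+\tfrac N2P\,dr,\qquad P(0)=1,
\]
with another Hermitian Brownian motion $\tilde H$. This is the Brownian
motion on positive definite matrices. Its law is invariant under unitary
conjugation, and its eigenvalues $e^{\lambda_k}$ are distinct for $r>0$
\cite{NRW,JO}.

Write $P=Ue^\lambda U^*$ and $dW=U^*d\tilde H\,U$. In the eigenbasis the
noise has entries $e^{(\lambda_k+\lambda_l)/2}dW_{kl}$. Note that
$e^{(\lambda_k+\lambda_l)/2}/(e^{\lambda_k}-e^{\lambda_l})=\gamma_{kl}$.
With the usual choice of phases for the columns $U_k$, It\^o's formula
gives
\begin{align*}
 d\lambda_k&=dW_{kk}+\frac12\sum_{l\ne k}\coth\frac{\lambda_k-\lambda_l}2\,dr,\\
 dU_k&=\sum_l\gamma_{kl}\,U_l\,dW_{lk}-\frac12\sum_l\gamma_{kl}^2\,U_k\,dr .
\end{align*}
By the Harish-Chandra formula,
$J_\rho(\lambda)\prod_{k<l}(\lambda_k-\lambda_l)
=\prod_{k<l}2\sinh\frac12(\lambda_k-\lambda_l)$.
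So, by \eqref{rn}, the first equation is that of $\mathbb D_\rho$. It
involves only the diagonal of $W$. Hence $\lambda$ is independent of the
off-diagonal increments of $W$ after $r_0$. The row $u=gU$ solves
\eqref{flow}, and $u(r_0)$ is standard Gaussian and independent of
$(\lambda,W)$. This proves the claim for $\mathsf a=\rho$.

Changing $\rho$ to $\mathsf a$ in \eqref{G} only changes the drifts of the
diagonal Brownian motions. Up to time $r$, the Girsanov density is
\begin{equation}\label{gir}
 e^{-r\,\tr(\mathsf a^2-\rho^2)/2}\prod_jG_{jj}(r)^{2(a_j-\rho_j)} .
\end{equation}
It is a function of $P(r)$, because $\prod_{j>N-n}G_{jj}^2$ is the
determinant of the lower right $n\times n$ corner of $P$. A functional of
the path $gPg^*$, once averaged over $g$, is invariant under conjugation
of the whole path $P$ by a fixed unitary matrix. For such functionals we
may replace \eqref{gir} by its average over conjugations.

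By the Gelfand--Naimark formula, the average of the product in \eqref{gir}
is $J_{\mathsf a}(\lambda)/J_\rho(\lambda)$. We recall the reason. After a
Haar conjugation, the eigenvalues of the corners are uniform on the
Gelfand--Tsetlin polytope \cite{Ba}. Passing to their logarithms produces
the Jacobian $\prod_jG_{jj}^{2(j-1)}$. This cancels
$\prod_jG_{jj}^{-2\rho_j}$ up to a power of $\det P$. The remaining
integral is the Gelfand--Tsetlin integral for $J_{\mathsf a}(\lambda)$, up
to a factor independent of $\mathsf a$. That factor is fixed by taking
$\mathsf a=\rho$.

The averaged density depends only on $\lambda(r)$. It therefore leaves the
conditional law of $u$ given $\lambda$ unchanged. By \eqref{rn} it turns
$\mathbb D_\rho$ into $\mathbb D_{\mathsf a}$.
\end{proof}

\subsection{A discrete stochastic heat equation}
From now on $\mathsf a=\diag(a,0,0,\dots)$. Each upper left block of $G$
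solves \eqref{G} in its own dimension, so we may take $G$ and $g$ infinite.
Put $v=gG$, $v^{(j)}=(v_1,\dots,v_j,0,0,\dots)$ and
\[
 S_j=|v_1|^2+\dots+|v_j|^2 .
\]
Then $S_N$ is the observable of Proposition \ref{spectral}. Equation
\eqref{P} in dimension $j$ gives
\[
 dS_j=v^{(j)}\,dH\,v^{(j)*}+\sum_{i\le j}(a_i+j-i+\tfrac12)|v_i|^2\,dr .
\]
Now $v^{(i)}v^{(j)*}=S_{i\wedge j}$ and
$\sum_{i\le j}(j-i)|v_i|^2=\sum_{i<j}S_i$. So the equation closes:
\begin{equation}\label{S}
 dS_j=\Big(\frac12S_j+\sum_{i<j}S_i+aS_1\Big)dr+d\mathcal M_j,\qquad
 d\langle\mathcal M_i,\mathcal M_j\rangle=S_{i\wedge j}^2\,dr,
\end{equation}
with continuous martingales $\mathcal M_j$. This is the second description.

For $0<\e\le1$ set
\begin{equation}\label{consts}
 \nu=\sum_{m\ge1}e^{-\e m},\quad
 \kappa=\frac12+\nu=\frac1\e+\frac\e{12}+O(\e^3),\quad
 \eta=\Big(\sum_{m\ge1}me^{-\e m}\Big)^{-1}=\e^2+O(\e^4).
\end{equation}
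Let $z_j(r)=e^{-\e j-\kappa r}S_j(r)$ for $j\ge1$, and $z_j=0$ for $j\le0$.
For $j\ge1$, equation \eqref{S} becomes
\begin{equation}\label{z}
\begin{gathered}
 dz_j=\sum_{m\ge1}e^{-\e m}(z_{j-m}-z_j)\,dr+a\,e^{-\e(j-1)}z_1\,dr+dn_j,\\
 d\langle n_i,n_j\rangle=e^{-\e|i-j|}z_{i\wedge j}^2\,dr .
\end{gathered}
\end{equation}
The first component is explicit:
\begin{equation}\label{z1}
 z_1(r)=e^{-\e}\,\mathcal E\,e^{B(r)-(\kappa-a)r},\qquad
 \mathcal E=|g_1|^2,\quad B=H_{11}.
\end{equation}
To $(r,j)$ we attach the macroscopic coordinates
\begin{equation}\label{coord}
 t=2\e r,\qquad x=r-j\eta .
\end{equation}
In the same way $r_0,r'$ correspond to $t_0,t'$. We write
$z^\e(t,x)=z_j(r)$ with $r=t/2\e$ and $j=\lfloor(r-x)/\eta\rfloor$.

\begin{proposition}\label{heat}
Let $\e\to0$. Suppose that $\kappa-a\to w\in\R$, or that $a=0$ and
$w=\infty$. Then, jointly for finitely many sequences
$(t_\e,x_\e)\to(t,x)\in(0,\infty)\times\R$, the variables
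$z^\e(t_\e,x_\e)$ converge in law to $Z(t,x)$.
\end{proposition}

\begin{proof}
Macroscopic times stay bounded throughout. The constants $C,K$ do not
depend on $\e$ and may change from line to line. We write $\|\cdot\|_q$
for the $L^q$ norm of a random variable, $q\ge2$.

\medskip\noindent{\it Step 1: the random walk.}
Let $Y_r$ start at $0$ and jump by $m\ge1$ at rate $e^{-\e m}$. Let
\[
 p_r(n)=\mathbb P(Y_r=n),\qquad
 \bar p_r(n)=\sum_{m\ge0}e^{-\e m}p_r(n-m).
\]
The variable $r-\eta Y_r$ is centred, has variance $t(1+O(\e))$, and its
jumps have exponential tails on the scale $\e$. Summing a geometric series
shows that, for $|\theta|\le\pi$,
\[
 \big|\E e^{i\theta Y_r}\big|
 \le\exp\Big(-\frac{r}{C\e}\,\frac{\theta^2}{\e^2+\theta^2}\Big).
\]
We obtain, for each fixed $K$ and small $\e$,
\begin{equation}\label{walk}
 \E e^{K|r-\eta Y_r|}\le C,\qquad
 \sup_n\big|\eta^{-1}p_r(n)-\Phi_t(r-n\eta)\big|\to0,\qquad
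 \bar p_r\le\frac{C\e}{\sqrt t}.
\end{equation}
The second statement follows by Fourier inversion, and is uniform for $t$
bounded away from $0$. The third follows from Esseen's inequality: any
interval of length $1/\e$ has probability at most
$C\e^{-1}\int_{|\theta|\le\e}|\E e^{i\theta Y_r}|\,d\theta\le C\sqrt{\e/r}$.

With $\zeta=e^{-\e}s$ we have
$\sum_n\bar p_r(n)s^n=(1-\zeta)^{-1}\exp\{r(\frac\zeta{1-\zeta}-\nu)\}$.
Hence, for $K>0$,
\[
 \int_0^\infty e^{-Kr}\bar p_r(n)\,dr=\frac{\varrho^n}{K+\nu},\qquad
 \varrho=\frac{1+(K+\nu)^{-1}}{1+\nu^{-1}}=e^{-K\eta(1+O(\e))}.
\]
Since $0\le a\le C\nu$ and $\e j\eta\le t/2+\e|x|$, it follows that
\begin{equation}\label{resolvent}
 a\int_0^re^{Kr'}\,\bar p_{r-r'}(j-1)\,dr'\le Ce^{(K+1)|x|}.
\end{equation}

\medskip\noindent{\it Step 2: moments and continuity.}
For $0\le r_0<r$, Duhamel's formula for \eqref{z} reads
\begin{equation}\label{duhamel}
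 z_j(r)=\big(p_{r-r_0}*z(r_0)\big)_j
 +a\int_{r_0}^r\bar p_{r-r'}(j-1)\,z_1(r')\,dr'
 +\int_{r_0}^r\sum_ip_{r-r'}(j-i)\,dn_i(r').
\end{equation}
By \eqref{z1}, $\|z_1(r')\|_q\le Ce^{Kr'}$. So by \eqref{resolvent} the
source term has norm at most $Ce^{K|x|}$. Applying \eqref{resolvent} with
$K+1$ also shows that
\begin{equation}\label{late}
 \text{for bounded $x$, the part $r'\ge R$ of the source term has norm
 at most $Ce^{-R}$.}
\end{equation}
The quadratic variation of the last term of \eqref{duhamel} is at most
\[
 2\int_{r_0}^r\sum_ip_{r-r'}(j-i)\,\bar p_{r-r'}(j-i)\,z_i(r')^2\,dr' .
\]
By \eqref{walk} and the Burkholder and Minkowski inequalities, its squared
$L^q$ norm is therefore at most
\begin{equation}\label{bdg}
 C\int_{t_0}^t\frac{dt'}{\sqrt{t-t'}}\,\big(p_{r-r'}*\|z(r')\|_q^2\big)_j .
\end{equation}

Let $\psi(r)=p_r*(je^{-\e j}1_{j\ge1})$. Then
\begin{equation}\label{psi}
 \psi_j(r)=\sum_{m\ge1}e^{-\e m}\bar p_r(j-m)\le Ct^{-1/2},
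\end{equation}
and $\|(p_r*z(0))_j\|_q\le C\psi_j(r)$, because
$S_j(0)=\sum_{i\le j}|g_i|^2$. Take $r_0=0$ and iterate the resulting
inequality for $\|z\|_q^2$. The $n$-fold time integral gains a factor
$C^n/\Gamma(n/2)$. The remainder tends to zero, since for fixed $j$ and $\e$
only finitely many components occur and they have finite moments. We get
\begin{equation}\label{moment}
 \|z_j(r)\|_q^2\le C\big(t^{-1/2}\psi_j(r)+e^{K|x|}\big).
\end{equation}

Now let $(t_1,x_1)$ and $(t_2,x_2)$, with $t_1\le t_2$, lie in a compact
subset of $(0,\infty)\times\R$, at distance at most a small number $d$.
Apply \eqref{duhamel} to both with $t_0=t_1-d^{4/5}$. The martingale terms
have norm $O(d^{1/5})$ by \eqref{bdg} and \eqref{moment}. The source terms
tend to zero by \eqref{late}. By \eqref{walk} and \eqref{moment}, the
difference of the first terms has norm at most
\[
 C\int\big|\Phi_{t_1-t_0}(x_1-y)-\Phi_{t_2-t_0}(x_2-y)\big|\,e^{K|y|}dy+o(1)
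 \le Cd^{1/5}+o(1).
\]
Thus, with the supremum taken over all such pairs,
\begin{equation}\label{equi}
 \limsup_{\e\to0}\ \sup\|z^\e(t_1,x_1)-z^\e(t_2,x_2)\|_q\le Cd^{1/5}.
\end{equation}

Choose a subsequence along which $\mathcal E$, $B$ and the values of $z^\e$
at rational points converge jointly in law. By \eqref{equi} and
Kolmogorov's criterion, the limit extends to a continuous field $\tilde Z$
on $(0,\infty)\times\R$. It satisfies \eqref{class}, since
$\psi_j(r)\to\Phi_t(x)$. By \eqref{equi}, the values of $z^\e$ at convergent
sequences of points converge jointly. By Riemann sum approximation and
\eqref{moment}, so do integrals of $z^\e$ and $(z^\e)^2$ against compactly
supported or Gaussian test functions, at times bounded away from $0$. All
these variables are bounded in every $L^q$. It remains to identify
$\tilde Z$.

\medskip\noindent{\it Step 3: the martingale problem.}
For $\phi\in C_c^\infty(\R)$ put
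$(z,\phi)_t=\eta\sum_j\phi(r-j\eta)z_j(r)$, and consider times
$t\ge t_0>0$. On the support of $\phi$ we have $j\ge\e^{-3}/C$. So the
source term of \eqref{z} contributes $O(e^{-\e^{-2}/C})$ in $L^q$. Apart
from it,
\[
 d(z,\phi)_t=(z,D_\e\phi)_t\,dt+d\mathcal N_t,\qquad
 d\langle\mathcal N\rangle_t=(z^2,\phi\,\phi_\e)_t\,dt,
\]
where $\mathcal N$ is a martingale and
\begin{align*}
 D_\e\phi(x)&=\frac1{2\e}\sum_{m\ge1}e^{-\e m}
   \big(\phi(x-m\eta)-\phi(x)+m\eta\,\phi'(x)\big),\\
 \phi_\e(x)&=\frac\eta{2\e}\Big(\phi(x)+2\sum_{m\ge1}e^{-\e m}\phi(x-m\eta)\Big).
\end{align*}
By Taylor's formula, $\phi_\e=\phi+O(\e)$ and
$D_\e\phi=\frac12\phi''+O(\e e^{-K|x|})$ for every $K$. Passing to the
limit, we find that
\[
 \int\tilde Z(t,x)\phi(x)\,dx-\frac12\int_{t_0}^t\!\!\int\tilde Z\,\phi''\,dx\,dt'
\]
is a martingale with quadratic variation
$\int_{t_0}^t\int\tilde Z^2\phi^2\,dx\,dt'$.

This holds in the filtration generated by $\tilde Z$ together with the
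whole of $(\mathcal E,B)$. Indeed, for each $R$, the variables $\mathcal E$
and $B|_{[0,R]}$ are known at the macroscopic time $2\e R$, which is
eventually less than $t_0$. By the martingale representation theorem
\cite{KS,BeG}, on an enlarged space there is a white noise $\xi$,
independent of $(\mathcal E,B)$, such that for all $t>t_0>0$
\begin{equation}\label{mild0}
 \tilde Z(t,x)=\Phi_{t-t_0}*\tilde Z(t_0,\cdot)(x)
 +\int_{t_0}^t\!\!\int\Phi_{t-t'}(x-x')\tilde Z(t',x')\,\xi(dt'dx').
\end{equation}

\medskip\noindent{\it Step 4: the initial condition.}
Fix $(t,x)$ and let $t_0<t/2$. The first term on the right of
\eqref{mild0} is the limit of $(p_{r-r_0}*z(r_0))_j$. By Duhamel's formula
on $[0,r_0]$, the latter equals
\[
 (p_r*z(0))_j+a\int_0^{r_0}\bar p_{r-r'}(j-1)\,z_1(r')\,dr'
 +\int_0^{r_0}\sum_ip_{r-r'}(j-i)\,dn_i(r').
\]
As in \eqref{bdg}, and by \eqref{moment}, the last term has second moment
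$O(\sqrt{t_0})$. The first term tends to $\Phi_t(x)$ by \eqref{walk}. Indeed
$\eta\sum_iz_i(0)\to1$ in $L^2$, and this mass is concentrated at
macroscopic distance $O(\e)$ from the origin. If $w$ is finite,
\eqref{walk} gives $a\,\bar p_{r-r'}(j-1)\to\Phi_t(x-r')$, locally uniformly
in $r'$. By \eqref{z1} and \eqref{late}, the second term then tends to
$\int_0^\infty\Phi_t(x-r')\,\mathcal Ee^{B(r')-wr'}dr'$.

Hence $\Phi_{t-t_0}*\tilde Z(t_0,\cdot)(x)\to\Phi_t*Z_0(x)$ in $L^2$ as
$t_0\to0$. So $\tilde Z$ solves \eqref{mild} and satisfies \eqref{class}.
Every subsequential limit thus has the law of $Z$.
\end{proof}

\subsection{The eigenvector flow in infinite dimensions}
To take the limit in Proposition \ref{spectral}, we must show that in
\eqref{flow} no influence arrives from $k=\infty$. Put
\[
 c_{kl}=\gamma_{kl}^2,\qquad c_k=\sum_lc_{kl},\qquad
 Q(x)=\sup_k\sum_lc_{kl}(x)\frac{(k-l)^2}{kl}.
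\]
By (c), each $c_k$ is bounded on $[-L,L]$.

\begin{lemma}\label{Q}
Almost surely $\int_{-L}^LQ(x)\,dx<\infty$.
\end{lemma}

\begin{proof}
Let $y$ be bounded and $R\ge1$. The functions $b_{\omega-y}$ and
$b'_{\omega-y}$ are uniformly bounded on $(-\infty,0]$. This is because the
integrals of $\Ai$ over intervals are bounded, and
$b_\omega'=\Ai-\omega b_\omega$ for finite $\omega$. Also
$\int_{-R}^\infty\Ai^2\le CR^{1/2}$ and
$\int_{-R}^\infty(\Ai')^2\le CR^{3/2}$. Hence
\[
 |\partial_s^i\partial_{s'}^jK_{\omega-y}(s,s')|\le CR^{(1+i+j)/2}
 \qquad\text{on }[-R,0]^2,\quad i,j\in\{0,1\}.
\]
Subtracting rows and columns in the $2\times2$ determinant, we see that the
two-point function is at most $C\min\{R,\,R^2(s-s')^2\}$ there. For the
points $s_k=A^\omega_k(y)+y^2$ this gives
\begin{equation}\label{pairs}
 \E\sum_{k\ne l}\frac{1\{s_k,s_l\in[-R,0]\}}{(s_k-s_l)^2}\le CR^{5/2}.
\end{equation}

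By (c), the pairs with $l\ge2k$ or $k\ge2l$ satisfy
$c_{kl}\le C\exp(-\max(k,l)^{2/3}/C)$, with a random $C$ independent of
$x$. Their contribution to $Q$ is bounded.

For the other pairs let $d_j=\ell_j-\ell_{j+1}$. By Jensen's inequality,
\[
 c_{kl}\le(\ell_k-\ell_l)^{-2}
 \le|k-l|^{-3}\sum_{k\wedge l\le j<k\vee l}d_j^{-2}.
\]
So their contribution to $Q$ is at most
\[
 C\sum_{m=1,2,4,\dots}\frac{\log2m}{m^2}\sum_{m/2\le j<4m}d_j^{-2}.
\]
Each term is continuous in $x$. By (c), for all large $m$ the points $s_j$
in the $m$-th term lie in $[-Cm^{2/3},0]$, with a deterministic $C$.
Restrict the inner sum to such points. By \eqref{pairs} its expectation is
then $O(m^{5/3})$, uniformly in $x$. Since $m^{-1/3}\log2m$ is summable over
dyadic $m$, the lemma follows.
\end{proof}

For the rest of this subsection we fix $\ell$ satisfying (c) and Lemma
\ref{Q}, and take expectations over $g$ and $W$. Call a real antisymmetric
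array $\gamma'(x)$ {\it finite} if it is continuous and only finitely many
of its entries are nonzero. For such coefficients \eqref{flow} has the
solution $u'=gU'$, with $U'$ unitary and independent of $g$. So $u'(x)$ has
the law of $g$.

\begin{lemma}\label{stable}
The system \eqref{flow} has a unique solution $u$. Suppose that
$\gamma^{(n)}$ are finite arrays with
\begin{equation}\label{rowconv}
 \int_{-L}^L\sum_l\big(\gamma^{(n)}_{kl}-\gamma_{kl}\big)^2dx\to0
 \qquad\text{for every }k.
\end{equation}
Then the corresponding solutions satisfy $u_k^{(n)}(x)\to u_k(x)$ in $L^2$,
uniformly in $x$. Moreover
\begin{equation}\label{sup}
 \E\sup_x|u_k(x)|^2\le C\Big(1+\int_{-L}^Lc_k\,dx\Big),\qquad
 \int_{-L}^Lc_k\,dx\le2k^2\int_{-L}^LQ\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $u',u''$ be solutions with coefficients $\gamma',\gamma''$ and the same
$g,W$. Put
\[
 f_k=\tfrac12\E|u_k'-u_k''|^2=1-{\rm Re}\,\E\,u_k'\overline{u_k''}\in[0,2].
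\]
It\^o's formula gives $f_k(-L)=0$ and
\begin{equation}\label{f}
 \frac{df_k}{dx}=\sum_l\gamma'_{kl}\gamma''_{kl}(f_l-f_k)
 +\frac{1-f_k}2\sum_l(\gamma'_{kl}-\gamma''_{kl})^2 .
\end{equation}
Let both $\gamma'$ and $\gamma''$ tend to $\gamma$ in the sense of
\eqref{rowconv}; either may equal $\gamma$. By \eqref{f} the functions $f_k$
are equicontinuous for each $k$. Any subsequential limit is a bounded
nonnegative solution of
\[
 \frac{df_k}{dx}=\sum_lc_{kl}(f_l-f_k),\qquad f(-L)=0.
\]

We claim that such a solution vanishes. Let $\chi_k=(1/k-1/n)_+$. From
\[
 (f_k-f_l)(\chi_k^2f_k-\chi_l^2f_l)
 =(\chi_kf_k-\chi_lf_l)^2-f_kf_l(\chi_k-\chi_l)^2
\]
we get
\[
 \frac d{dx}\sum_k\chi_k^2f_k^2
 \le\sum_{k,l}c_{kl}\frac{(k-l)^2}{kl}\,\frac{f_k}k\,\frac{f_l}l
 \le Q(x)\sum_k\frac{f_k^2}{k^2}.
\]
Integrate and let $n\to\infty$. Lemma \ref{Q} and Gronwall's inequality give
$f=0$.

This proves uniqueness. It also shows that the solutions for the
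truncations $\gamma_{kl}1_{k,l\le n}$ are Cauchy in $L^2$, uniformly in $x$.
Their limit solves \eqref{flow}, and the same argument gives the asserted
convergence. In particular $u(x)$ has the law of $g$.

The drift of $|u_k|^2$ is at most $\sum_lc_{kl}|u_l|^2$. Its martingale part
has expected quadratic variation $2\int c_k\,dx$. Doob's inequality gives
the first bound in \eqref{sup}. The second holds because
$(k-l)^2/kl\ge1/(2k^2)$ for $l\ne k$.
\end{proof}

\subsection{Edge scaling}
\begin{proof}[Proof of Theorem \ref{main}]
The statements on \eqref{flow} are contained in Lemma \ref{stable} and its
proof. The series in \eqref{identity} converges uniformly by \eqref{sup}
and (c). It suffices to compare finite-dimensional laws.

Let $\e\to0$ along a sequence and take
\[
 T=\frac t{2\e},\qquad N=\lfloor T/\eta\rfloor,\qquad
 a=\sqrt{N/T}\,\big(1-\omega N^{-1/3}\big),
\]
with $a=0$ if $\omega=\infty$. From \eqref{consts},
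\begin{equation}\label{scales}
 \sqrt T\,N^{-1/6}\to\sigma,\qquad \kappa-\sqrt{N/T}\to0,\qquad
 \e N+\kappa T-2\sqrt{NT}\to\frac t{24}.
\end{equation}
For the last limit, note that $\kappa T=T/\e+t/24+o(1)$ and
\[
 \e N+T/\e-2\sqrt{NT}=\big(\sqrt{\e N}-\sqrt{T/\e}\big)^2=O(\e^2).
\]
If $\omega$ is finite, \eqref{scales} gives $\kappa-a\to\omega/\sigma=w$.
The point $(r,j)=(T+x,N)$ has macroscopic coordinates
$(t+2\e x,\,x+O(\eta))$. By Proposition \ref{heat},
\begin{equation}\label{left}
 z_N(T+x)\longrightarrow Z(t,x)
\end{equation}
in finite-dimensional laws.

On the other hand, let $\lambda$ be the eigenvalues of \eqref{dbm} with the
present $a$. Proposition \ref{spectral} gives, as processes on $[-L,L]$,
\begin{equation}\label{right}
 z_N(T+x)\overset d=\sum_{k=1}^N|u^N_k(x)|^2e^{\ell^N_k(x)},\qquad
 \ell_k^N(x)=\lambda_k(T+x)-\e N-\kappa(T+x).
\end{equation}
Here $u^N$ solves \eqref{flow} with the finite array $\gamma^N$ built from
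$\ell^N$. By Brownian scaling, (a) and \eqref{scales}, the curves
$\ell_k^N$ converge jointly in law to $\ell_k$, uniformly on $[-L,L]$. By
Skorokhod's theorem we may assume that they converge almost surely.

We next control the lower lines. For $a=0$, Proposition \ref{spectral},
\eqref{duhamel} and \eqref{psi} give
\[
 \E\,\tr e^{H(r)}=\E S_N(r)=e^{\e N+\kappa r}\psi_N(r)
 \le C(\e r)^{-1/2}e^{\e N+\kappa r}.
\]
This holds for every $N$. We use it with $(\e/2,r/4)$ in place of $(\e,r)$.
The exponent becomes $\frac12(\e N+\kappa r)+O(\e r)$, and $H(r/4)$ has the
law of $H(r)/2$. By interlacing we conclude, for every $\omega$, that
\[
 \sup_N\sup_{|x|\le L}\E\sum_{k\ge2}e^{\ell^N_k(x)/2}<\infty .
\]
Now $\sum_{k>n}e^{\ell^N_k}\le e^{\ell_n^N/2}\sum_{k\ge2}e^{\ell^N_k/2}$.
Hence, in probability, as $N\to\infty$ and then $n\to\infty$,
\begin{equation}\label{tail}
 \sum_{k>n}e^{\ell_k^N(x)}\to0\quad\text{for each }x,\qquad
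 \int_{-L}^L\sum_{k>n}e^{\ell^N_k(x)}dx\to0 .
\end{equation}

We have $(\gamma^N_{kl})^2\le Ce^{\ell^N_l-\ell^N_k}$ whenever
$\ell^N_k-\ell^N_l\ge1$. So \eqref{tail} and the strict ordering of $\ell$
imply \eqref{rowconv} for $\gamma^N$ in probability, and thus almost surely
along a subsequence. Use the same $g,W$ for all $N$. Lemma \ref{stable}
gives $u_k^N(x)\to u_k(x)$ in probability. Given $\ell^N$, the part $k>n$ of
the sum in \eqref{right} has mean $\sum_{k>n}e^{\ell_k^N(x)}$, which is
negligible by \eqref{tail}. So that sum converges in probability to
$\sum_k|u_k(x)|^2e^{\ell_k(x)}$. Together with \eqref{left}, this proves
\eqref{identity}.

Finally, for the truncations in Lemma \ref{stable} we have
$\E|u_k^{(n)}-u_k^{(m)}|^2=\E\|U_k^{(n)}-U_k^{(m)}\|^2$. So the columns of
the unitary matrices $U^{(n)}$ converge to orthonormal columns $U_k$, and
$u=gU$. Formula \eqref{laplace} follows from \eqref{identity} and the
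Gaussian integral $\E e^{-gVg^*}=\det(1+V)^{-1}$, valid for positive trace
class operators $V$.
\end{proof}

\subsection{Long time limit}
\begin{proof}[Proof of Theorem \ref{long}]
Apply Theorem \ref{main} with $L=2\sigma^2M$, and set $E=|g_1|^2$. Write
$A=A^\omega$. Then \eqref{coupling} holds with
\begin{equation}\label{R}
 Ee^{R_t(y)}=|u_1(x)|^2+\sum_{k\ge2}|u_k(x)|^2e^{\sigma(A_k(y)-A_1(y))},
 \qquad x=2\sigma^2y .
\end{equation}
We condition on $A$. Below, $C_A$ is finite and depends on $A$ and $M$ but
not on $\sigma\ge1$.

For $k\ge2$ we have $e^{\sigma(A_k-A_1)}\le e^{-\sigma\delta}e^{A_k-A_2}$.
By (c) it follows that
$I:=\int c_1\,dx\le C_A\sigma^2e^{-\sigma\delta}$. Equation \eqref{flow} and
Doob's inequality give
\[
 \E\big[\sup_x|u_1(x)-g_1|^2\bigm|A\big]\le C(I+I^2)
 \le C_A\sigma^2e^{-\sigma\delta}.
\]
The integral $\int c_k\,dx=\int2\sigma^2c_k\,dy$ decreases in $\sigma$,
because $\sigma/\sinh(\sigma s)$ does for $s>0$. By \eqref{sup} at
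$\sigma=1$, it is at most $C_Ak^2$. Therefore
\[
 \E\Big[\sup_{|y|\le M}\sum_{k\ge2}|u_k|^2e^{\sigma(A_k-A_1)}\Bigm|A\Big]
 \le C_Ae^{-\sigma\delta}\sum_{k\ge2}k^2\sup_{|y|\le M}e^{A_k-A_2}
 \le C_Ae^{-\sigma\delta}.
\]
Inserting both bounds in \eqref{R} and taking logarithms proves the first
claim.

Fix $y$. By \eqref{R}, the variable $\log E+R_t(y)$ lies between
\[
 \log|u_1(x)|^2\qquad\text{and}\qquad
 \log\sum_k|u_k(x)|^2e^{A_k(y)-A_1(y)} .
\]
The laws of these two bounds do not depend on $\sigma$. They are integrable
by \eqref{inter}, since $\E|A^\infty_1(y)|$ and $\E\sum_ke^{A_k^\infty(y)}$
are finite. So $\sigma(X_t(y)-A_1(y))\to\log E$ in $L^1$. By the mean value
theorem,
\[
 \sigma\big(F(X_t(y_1),\dots,X_t(y_m))-F(\mathbf A)\big)
 \longrightarrow\log E\,\sum_j\partial_jF(\mathbf A)
\]
in $L^1$. Since $E$ is independent of $A$ and $\E\log E=-\gamma_{\rm E}$,
this is \eqref{expansion}.
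\end{proof}

\section{Conclusion}\label{concl}
The edge of Dyson's Brownian motion, with or without a deterministic
source, describes the KPZ equation exactly at every finite time and at all
points of space. Both are limits of one matrix process. The lines are the
logarithms of its eigenvalues, and the solution of the stochastic heat
equation is one of its quadratic forms. At a single point a Gaussian
quadratic form depends in law only on the eigenvalues, which explains why
the one-point formula is determinantal. At several points it also depends
on the relative position of the eigenvectors, which is governed by
\eqref{flow}. For large times the top eigenvector freezes, and only the top
line remains.

Formula \eqref{laplace} is an average of inverse Fredholm determinants, and
we do not claim that it reduces to a single determinant. Proposition
\ref{heat} holds jointly at different times, but there the size of the
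matrix changes, and we have not given a spectral description of that limit.

\end{document}
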